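\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\def\P{{\mathbf P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[List decoding codes on varieties up to the designed distance]{List decoding algebraic--geometric codes on higher--dimensional varieties up to the designed distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the decoding of the code obtained by evaluating polynomials of degree at most $k$ at rational points of a variety of any fixed dimension. In large characteristic, and for varieties of bounded degree in a fixed projective space, we give a deterministic list decoder whose radius is asymptotically the whole designed distance and whose running time is polynomial in the size of the field. The same method decodes Reed--Muller codes on an arbitrary product set $S^r$ from a fraction $1-k/|S|-\varepsilon$ of errors, which is optimal up to $\varepsilon$. The proof propagates differential equations from one curve of a fibration to the others.
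\end{abstract}

\maketitle

\noindent\textbf{AMS Classification:} 94B35, 94B27, 14G50, 12H05.

\noindent\textbf{Keywords:} Algebraic--geometric codes, Reed--Muller codes, list decoding, algebraic differential equations.

\section*{Introduction}

Once a lower bound for the minimum distance of a code is known, one wants an efficient algorithm correcting as many errors as this bound allows. For codes on curves, half the Goppa designed distance has been reached for decades, and the list decoder of Guruswami and Sudan \cite{GS} reaches the corresponding Johnson radius. Recently, Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} showed that Reed--Solomon codes over prime fields can be list decoded almost up to their minimum distance (see also \cite{HKS}).

On a variety of dimension $r\geq2$, a general designed distance is provided by the work of Aubry \cite{Aubry} and Lachaud \cite{Lachaud}, and other bounds are given in \cite{Hansen,CLP}. Decoding has lagged far behind. Little observed in his survey \cite{Little} that ``the development of efficient encoding and decoding algorithms for these codes has not really begun''. Voloch and Zarzar \cite{VZ} proposed to decode on a surface by restriction to curves, and Sudan's algorithm has been adapted to some affine variety codes \cite{GT} and to toric codes \cite{BGT}.

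The difficulty is already visible for polynomials of degree at most $k=\theta|S|$ evaluated on a product set $S^r$. This Reed--Muller code has relative distance $1-\theta$. Direct interpolation corrects a fraction $1-\theta^{1/(r+1)}$ of errors. Pellikaan and Wu \cite{PW} reach the Johnson radius $1-\sqrt\theta$ when $S$ is the whole field. For an arbitrary $S$, Kim and Kopparty \cite{KK} reach half the minimum distance and leave list decoding open. The radius $1-\theta-\varepsilon$ is obtained in \cite{BHKS} for multiplicity codes, where many derivatives are transmitted together with each value.

In this article we show that, in large characteristic, the designed distance itself can be approached in every dimension (Theorem \ref{main}). For Reed--Muller codes on arbitrary product sets, this gives the optimal radius $1-\theta-\varepsilon$ (Corollary \ref{RM}). To our knowledge, no radius beyond the Johnson bound was known in either generality.

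A single curve through all the evaluation points has in general a genus at least comparable to the length of the code, which is too large for the method of \cite{BCPZZ}. We therefore cut the variety into curves of bounded degree, called \textit{rows}. On a row with few errors, that method yields a differential equation for the message. Such rows may be rare, and the equation does not determine the message on them. Our main observation is that it does not have to: for the purpose of interpolation, \textit{a row on which the message satisfies a known differential equation is as good as a row on which the message is known} (Lemma \ref{row}). These rows can then be removed at the benefit of a drop in degree, so that rows with more errors receive an equation in their turn. After a bounded number of rounds, one gets an equation on the whole variety.

Several ingredients are borrowed. The substitution of Lemma \ref{point} and the weighting of the monomials are due to \cite{BCPZZ}. Interpolation with large multiplicity in many variables goes back to Parvaresh and Vardy \cite{PV}, and we solve the final equations by a multivariate form of Kopparty's power series method \cite{Kopparty}. Exchanging a hypersurface for a drop in degree is the classical residual argument, used for codes in \cite[Lemma 5.1]{Couvreur}. Rows of decreasing degree also appear in \cite{KK}.

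\subsection*{Contents}
Section \ref{seccodes} recalls the codes. Section \ref{secstd} introduces standard hypersurfaces and differential equations on them. Section \ref{secmain} contains the main theorem and its ``grid version'', which are illustrated in Section \ref{secex}. Two interpolation lemmas are proved in Section \ref{sectools}. Section \ref{secprop} constructs the equations and Section \ref{secend} solves them. A count of monomials is postponed to the appendix.

\section{Codes on varieties}\label{seccodes}

Throughout, $\F_q$ is a finite field of characteristic $p$ and $k\geq1$. Let $X\subset\P^N$ be a geometrically integral variety over $\F_q$ of dimension $r\geq2$ and degree $h$, not contained in the hyperplane at infinity. Let $\Delta$ be a set of $n$ rational points of $X\cap\A^N$. We denote by $L_k$ the space of functions on $X\cap\A^N$ induced by polynomials of degree at most $k$, and we set
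$$C(X,\Delta,k):=\{(f(P))_{P\in\Delta}\ |\ f\in L_k\}.$$
The zero locus of a nonzero $f\in L_k$ has degree at most $hk$, and hence contains at most $hkq^{r-1}$ affine rational points. Thus the minimum distance is at least the \textit{designed distance}
$$\delta:=n-hkq^{r-1}.$$
This is the affine form of the bound of \cite{Aubry,Lachaud}; for surfaces, see also \cite{CLP}.

It costs nothing to allow several symbols at each position. A \textit{received word of width $\ell$} is a family $(\Lambda_P)_{P\in\Delta}$ of subsets of $\F_q$ with at most $\ell$ elements. The \textit{agreement} of $f$ is the number of $P\in\Delta$ such that $f(P)\in\Lambda_P$. List decoding is the case $\ell=1$.

\section{Standard hypersurfaces and differential equations}\label{secstd}

\subsection{Standard hypersurfaces}

\begin{defn}
Assume $p>h$. A hypersurface $X\subset\A^{r+1}$ over $\F_q$ is \textit{standard of degree $h$} if it has an equation $\Phi(x_1,\ldots,x_r,w)$ of total degree $h$, monic of degree $h$ in $w$, with the following property: for each $i$, as a polynomial in $(x_i,w)$ over the field $\F_q(x_j,\ j\neq i)$, it is absolutely irreducible.
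\end{defn}

The equation $\Phi=w$ gives $X=\A^r$. In general, $\Phi$ is absolutely irreducible, and the coordinate ring $A$ of $X$ is free of rank $h$ over $\F_q[x_1,\ldots,x_r]$. We write $\Nm$ for the norm of this extension. Homogenising shows that
\begin{equation}\label{norm}
\deg\Nm(g)\leq hD\qquad\text{for all }g\in L_D.
\end{equation}

Let $S\subset\F_q$ have $s$ elements. A \textit{grid point} is a rational point of $X$ whose first $r$ coordinates lie in $S$. It is \textit{ramified} if $\Phi_w:=\partial\Phi/\partial w$ vanishes at it. We write $x:=x_1$ and $y:=(x_2,\ldots,x_r)$. For $b\in S^{r-1}$, the \textit{row} $b$ is the plane curve $\Phi(x,b,w)=0$. It contains at most $hs$ grid points, and it is called \textit{regular} if $\Phi(x,b,w)$ is irreducible.

We use the Schwartz--Zippel lemma with multiplicities \cite{DKSS}: a nonzero polynomial $G$ in $\nu$ variables satisfies
\begin{equation}\label{SZ}
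\sum_{a\in S^\nu}\operatorname{mult}_a(G)\leq s^{\nu-1}\deg G.
\end{equation}

\begin{lem}\label{basic}
Let $X$ be standard of degree $h$.
\begin{enumerate}[(i)]
\item A nonzero element of $L_k\otimes\overline{\F}_q$ vanishes at no more than $hks^{r-1}$ grid points. Its order at any point where $\Phi_w\neq0$ is at most $hk$.
\item There are at most $h^2s^{r-1}$ ramified grid points, and at most $C_hs^{r-2}$ rows which are not regular, where $C_h$ depends only on $h$.
\end{enumerate}
\end{lem}

\begin{proof}
If $g$ vanishes at $\nu$ points above $a\in S^r$, then the matrix of multiplication by $g$ has corank at least $\nu$ at $a$. Hence $\operatorname{mult}_a\Nm(g)\geq\nu$, and (\ref{norm}) and (\ref{SZ}) give the first assertion. The second one holds because $g$ divides its norm.

The bound on ramified points is (i) applied to $\Phi_w$. By Noether's theorem \cite[Theorem V.2A]{Schmidt}, a bivariate polynomial of degree $h$ fails to be absolutely irreducible exactly when certain forms in its coefficients vanish, and the degrees of these forms are bounded in terms of $h$. Applied to $\Phi$, one of them gives a nonzero polynomial in $y$. We conclude by (\ref{SZ}).
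\end{proof}

\subsection{Differential equations}

In a ring of characteristic $p>d$ with a derivation $\partial$, set $g^{[j]}:=\partial^jg/j!$ for $j\leq d$. For a polynomial $R$ in $Y_0,\ldots,Y_d$ with coefficients in this ring, set
$$R[g]:=R(g,g^{[1]},\ldots,g^{[d]}).$$
If $Y_e$ is the last variable occurring in $R$, then $e$ is the \textit{order} of $R$ and $\partial R/\partial Y_e$ is its \textit{separant}. By the \textit{partial derivatives} of $R$ we mean its iterated derivatives with respect to the $Y_j$, including $R$ itself.

Unless otherwise stated, $\partial$ is $\partial/\partial x$. It extends to $A[1/\Phi_w]$ by $\partial w=-\Phi_x/\Phi_w$. It extends in the same way to the function field of a regular row $b$, and commutes with the restriction $g\mapsto g_b$ to this row. It also extends to the separable closure $K$ of $\F_q(x)$, and coefficientwise to $K[[y-b]]$.

\begin{lem}\label{separant}
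Let $B$ be a subring of a differential field and let $R\in B[Y_0,\ldots,Y_d]$ be nonzero of degree less than $p$. If $R[g]=0$, then some nonconstant partial derivative $R'$ of $R$, with separant $\sigma$, satisfies $R'[g]=0$ and $\sigma[g]\neq0$.
\end{lem}

\begin{proof}
Among the nonzero partial derivatives vanishing at $g$, take one of least degree. It is not constant, and its separant is a nonzero partial derivative of smaller degree.
\end{proof}

\begin{lem}\label{denominators}
Let $\sigma\neq0$ be a polynomial and let $\cD$ be a rational vector field such that $\sigma\cD$ has polynomial coefficients. Measure degrees with respect to any fixed subset of the variables, and assume that $\sigma$ and these coefficients have degree at most $a$. Then, for every polynomial $g$, the function $\sigma^{2j}\cD^jg$ is a polynomial of degree at most $\deg g+2ja$.
\end{lem}

\begin{proof}
Use induction and the identity
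$$\sigma^{2j+2}\,\cD(G/\sigma^{2j})=\sigma\cdot(\sigma\cD)G-2j\,G\cdot(\sigma\cD)\sigma.$$
\end{proof}

\section{Decoding up to the designed distance}\label{secmain}

\subsection{The statements}

\begin{thm}\label{main}
Fix $N$, $h$, $\ell$ and $0<\varepsilon<1$. There exist a constant $C$ and a deterministic algorithm with the following property. Let $X\subset\P^N$, $\Delta$ and $k$ be as in Section \ref{seccodes}, with $X$ given by its ideal and $p>h(k+h)$. Given a received word of width $\ell$, the algorithm lists in time $q^C$ all the $f\in L_k$ whose agreement is at least
$$hkq^{r-1}+\varepsilon q^r.$$
In particular, it list decodes $C(X,\Delta,k)$ from $\delta-\varepsilon q^r$ errors.
\end{thm}

\begin{rem}
By the Lang--Weil estimate \cite{LW}, $X$ has $q^r+O(q^{r-1/2})$ affine rational points. If $\Delta$ contains all of them, the running time is polynomial in $n$ and the loss is about $\varepsilon n$. Over a large prime field, the condition on $p$ is no restriction: when it fails, the required agreement exceeds $n$.
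\end{rem}

\begin{thm}[Grid version]\label{grid}
Fix $r\geq2$, $h$, $\ell$ and $0<\varepsilon<1$. There exists a constant $C$ with the following property. Let $X\subset\A^{r+1}$ be standard of degree $h$, let $S\subset\F_q$ have $s\geq2$ elements, and assume $p>hk$. For any received word of width $\ell$ on any set $\Delta$ of grid points, at most $s^C$ elements of $L_k$ have agreement at least
$$(hk+\varepsilon s)s^{r-1},$$
and a deterministic algorithm lists them in time $q^C$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{grid} $\Rightarrow$ Theorem \ref{main}]
We may assume that $q$ is large, since otherwise $k$ is bounded and exhaustive search applies. Let $x_0=0$ be the hyperplane at infinity. General linear forms $x_1,\ldots,x_r,w$ over $\overline{\F}_q$ have the following properties.
\begin{enumerate}[(a)]
\item The forms $x_0,\ldots,x_r$ have no common zero on $X$. They define a finite map of degree $h$ onto $\P^r$, which is separable as $p>h$.
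\item The function $w/x_0$ generates the corresponding field extension.
\item Any $r-1$ of the functions $x_i/x_0$ define a map to $\A^{r-1}$ with geometrically integral generic fibre. This is Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jouanolou}.
\end{enumerate}
These conditions are constructible, and the varieties $X$ form a bounded family over $\mathbf{Z}$. Hence the bad choices lie on a hypersurface whose degree is bounded in terms of $N$ and $h$, and there is a good choice over $\F_q$. We find it by trying all choices, each test being a computation of bounded size.

By (a)--(c), the minimal polynomial $\Phi$ of $w$ over $\F_q[x_0,\ldots,x_r]$ defines a standard hypersurface in the chart $x_0=1$. Let $f$ be a form of degree $k$. Since $f$ and $w$ are integral over this ring, the trace of $f\cdot\Phi(T)/(T-w)$ is a form of degree $k+h-1$ in $x_0,\ldots,x_r,T$. Its value at $T=w$ is $\Phi_wf$. Thus $\Phi_wf$ is a polynomial of degree at most $k+h-1$ on the hypersurface. In particular, the projection is injective where $\Phi_w\neq0$.

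Discard the at most $h^2q^{r-1}$ points of $\Delta$ where $\Phi_w$ vanishes, and multiply the other sets $\Lambda_P$ by $\Phi_w(P)$. For large $q$, Theorem \ref{grid} with $S=\F_q$, degree $k+h-1$ and parameter $\varepsilon/2$ gives a list containing $\Phi_wf$ for each required $f$. We recover $f$ by linear algebra modulo the ideal of $X$.
\end{proof}

\subsection{The proof of Theorem \ref{grid}}

We call \textit{candidate} an element of $L_k$ with the agreement required in Theorem \ref{grid}. We attach a differential equation to each row, and follow the proportion of rows on which a candidate satisfies its equation. Lemma \ref{residual} turns this proportion into a drop in degree along the rows. Proposition \ref{step} uses the drop to increase the proportion. Iterating gives an equation in the direction $x_1$ valid on all of $X$ (Corollary \ref{global}), and by symmetry one in each direction $x_i$. Section \ref{secend} shows that these $r$ equations leave only a bounded number of free Taylor coefficients.

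\section{Examples and applications}\label{secex}

\subsection{Reed--Muller codes on product sets}

Taking $\Phi=w$ in Theorem \ref{grid} gives the following statement.

\begin{cor}\label{RM}
Fix $r\geq2$ and $\varepsilon>0$. For every $S\subset\F_q$ and every $k<\min(p,|S|)$, the code of polynomials of degree at most $k$ on $S^r$ can be list decoded from a fraction $1-k/|S|-\varepsilon$ of errors in time $q^{O(1)}$, with lists of size $|S|^{O(1)}$.
\end{cor}

\begin{rem}
One cannot take $\varepsilon=0$. The $\binom{s}{k}$ products of $k$ distinct factors $x_1-a$, with $a\in S$, all lie at relative distance $1-k/s$ from the zero word. Their number is exponential in $s$ when $k/s$ is fixed in $(0,1)$.
\end{rem}

\begin{exmp}
For $r=2$ and $\theta=k/|S|$, the relative radii compare as follows.
$$
\begin{array}{|c|c|c|c|c|}
\hline
\theta&(1-\theta)/2&1-\theta^{1/3}&1-\sqrt\theta&\text{Corollary \ref{RM}}\\
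\hline
1/8&0.438&0.500&0.646&0.875-\varepsilon\\
1/4&0.375&0.370&0.500&0.750-\varepsilon\\
1/2&0.250&0.206&0.293&0.500-\varepsilon\\
\hline
\end{array}
$$
\end{exmp}

\subsection{Surfaces in $\P^3$}

Here $q=p$ is a large prime, $k=\theta p$, and $\Delta$ is the set of all affine rational points. This set has density about $1/p$ in $\F_p^3$, so one cannot simply treat the other points of the space as errors of a Reed--Muller code.

\begin{exmp}
On a smooth cubic surface with $\theta<1/3$, Theorem \ref{main} corrects a fraction $1-3\theta-\varepsilon$ of errors. For $\theta=1/12$ this is $3/4-\varepsilon$, while the Johnson radius of the designed distance is $1/2$. For any fixed $\theta<1/6$ the radius exceeds $n/2$, so we decode beyond half the true minimum distance without knowing it.
\end{exmp}

\begin{exmp}
On the quadric $x_3=x_1x_2$, the code is the tensor square of a Reed--Solomon code and has relative distance $(1-\theta)^2$. For $\theta<1/2$ we correct a fraction $1-2\theta-\varepsilon$ of errors, which is within $\theta^2+\varepsilon$ of this value.
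\end{exmp}

\section{Key tools for the proof}\label{sectools}

\subsection*{Context}
Fix $r,h,\ell,\varepsilon$ and set $\eta:=1/\lceil10h/\varepsilon\rceil$. Let $d$ be a large multiple of $1/\eta$, assume $p>d$, and set
$$m:=d^3,\qquad W:=(1+\eta)\frac{md}{\log d},\qquad V:=\frac{W^d}{(d!)^2}.$$
Lower bounds on $d$ will never depend on $s$, $k$ or $q$. For $c\in\mathbf{N}^d$, write $|c|:=\sum c_j$, $\|c\|:=\sum jc_j$ and $Y^c:=Y_1^{c_1}\cdots Y_d^{c_d}$. The next lemma is proved in Appendix \ref{append}.

\begin{lem}\label{count}
For large $d$, the number of $c\in\mathbf{N}^d$ such that
\begin{enumerate}[(i)]
\item $\|c\|\leq W$ and $|c|\leq(1+2\eta)m$ is at least $V/2$;
\item $\|c\|\leq W+m$ is at most $2d^{1/(1+\eta)}V$;
\item $\|c\|\leq W$ and $|c|\leq m$ is at most $8d\exp\bigl(-\frac12d^{\eta/(1+\eta)}\bigr)V$.
\end{enumerate}
\end{lem}

Let $U$ be the $\F_q$--span of the monomials $x^iY_0^aY^c$ with $i<\eta ms$, $a<\eta m$ and $c$ as in (i). Their degree in $Y_0,\ldots,Y_d$ is at most $(1+3\eta)m\leq2m$, and
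\begin{equation}\label{dimU}
\dim U\geq\eta^2m^2sV/2.
\end{equation}
Let $\cU$ be the space of polynomials in $y$ with coefficients in $U$ and degree less than $s$ in each of $x_2,\ldots,x_r$. The substitutions $y=b$, for $b\in S^{r-1}$, give an isomorphism
\begin{equation}\label{iso}
\cU\simeq U^{S^{r-1}}.
\end{equation}

\subsection{The conditions imposed by a point}

The following argument is that of \cite{BCPZZ}.

\begin{lem}\label{point}
If $d$ is large enough, then for each $(a,z)\in\F_q^2$ one can compute a subspace $U(a,z)\subset U$, of codimension less than $\dim U/(2h\ell s)$, with the following property. For $R\in U(a,z)$ and $g\in\F_q[[x-a]]$ with $g(a)=z$, the series $R[g]$ is divisible by $(x-a)^m$.
\end{lem}

\begin{proof}
Let $U(a,z)$ consist of the $R$ which become divisible by $T^m$ in $\F_q[T,E,Y_1,\ldots,Y_d]$ after the substitution
$$x=a+T,\qquad Y_0=z-\sum_{j=1}^d(-T)^jY_j+T^{d+1}E.$$
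Taylor's formula gives $z\equiv\sum_{j=0}^d(-T)^jg^{[j]}$ modulo $T^{d+1}$. So the substitution is satisfied by $Y_j=g^{[j]}$ and some power series $E$, which proves the divisibility.

A monomial $T^iE^lY^c$ with $i<m$ occurring after the substitution has $l<m/d$ and $\|c\|\leq W+m$. By Lemma \ref{count}(ii), the codimension is at most $2m^2d^{-\eta/(1+\eta)}V$. Compare with (\ref{dimU}).
\end{proof}

\subsection{The conditions imposed by a row}

An \textit{equation of complexity $\kappa$} is a nonzero $R\in\F_q[x,Y_0,\ldots,Y_\kappa]$ of degree at most $\kappa$ in the $Y_j$ and at most $\kappa s$ in $x$.

\begin{lem}\label{row}
Let $\kappa\geq1$ and let $d\geq\kappa$ be large enough in terms of $\kappa$, $r$ and $\eta$. For each $b\in S^{r-1}$ and each equation $R$ of complexity $\kappa$, one can compute a subspace $\cU(b,R)\subset\cU$, of codimension at most $\frac\eta2\dim U$, with the following property. Let $Q\in\cU(b,R)$ and let $g\in K[[y-b]]$ have a constant term $g_0$ with $R[g_0]=0$. Then $Q[g]$ lies in the ideal $(y-b)^m$.
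\end{lem}

\begin{proof}
\textbf{Step 1. The derivatives of a solution.}
Let $R'$ be a partial derivative of $R$ involving some $Y_j$. There are at most $(\kappa+1)^{\kappa+1}$ of them. Let $e$ be its order and $\sigma$ its separant. Define a derivation $\cD$ of $\F_q[x,Y_0,\ldots,Y_e,1/\sigma]$ by $\cD x=1$, by $\cD Y_j=(j+1)Y_{j+1}$ for $j<e$, and by
$$\cD Y_e=-\frac1\sigma\Bigl(\frac{\partial R'}{\partial x}+\sum_{j<e}(j+1)Y_{j+1}\frac{\partial R'}{\partial Y_j}\Bigr).$$
Set $J_j:=\cD^jY_0/j!$ for $0\leq j\leq d$. If $R'[g_0]=0$ and $\sigma[g_0]\neq0$, then differentiating the first relation shows that evaluation at $g_0$ takes $\cD$ to $\partial$. Hence
\begin{equation}\label{jets}
g_0^{[j]}=J_j[g_0]\qquad(0\leq j\leq d).
\end{equation}
By Lemma \ref{denominators}, each $\sigma^{2d}J_j$ is a polynomial of degree at most $3d\kappa$ in $Y_0,\ldots,Y_e$ and at most $2d\kappa s$ in $x$.

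\medbreak
\noindent\textbf{Step 2. The subspace.}
For $Q\in\cU$ and new variables $Z=(Z_0,\ldots,Z_d)$, expand
\begin{equation}\label{expand}
Q(x,y,Y+Z)=\sum_{\beta,\gamma}Q_{\beta,\gamma}(x,Y)\,(y-b)^\beta Z^\gamma.
\end{equation}
Define $\cU(b,R)$ by requiring the identities
\begin{equation}\label{conditions}
Q_{\beta,\gamma}(x,J_0,\ldots,J_d)=0\quad\text{in }\F_q(x,Y_0,\ldots,Y_e)
\end{equation}
for all $R'$ and all $\beta,\gamma$ with $|\beta|+|\gamma|<m$. Given $g$, choose $R'$ by Lemma \ref{separant}. Substitute $Y_j=g_0^{[j]}$ and $Z_j=g^{[j]}-g_0^{[j]}$ in (\ref{expand}). The terms with $|\beta|+|\gamma|<m$ vanish by (\ref{jets}) and (\ref{conditions}). The others lie in $(y-b)^m$, since each $Z_j$ lies in $(y-b)$.

\medbreak
\noindent\textbf{Step 3. The codimension.}
After multiplication by $\sigma^{4dm}$, the left side of (\ref{conditions}) is a polynomial of degree at most $5dm\kappa s$ in $x$ and at most $6dm\kappa$ in $Y_0,\ldots,Y_e$. So each identity amounts to at most $s(7dm\kappa)^{\kappa+2}$ linear conditions.

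There are at most $m^r$ choices for $(\beta,\gamma_0)$. Moreover, $Q_{\beta,\gamma}$ is zero unless $c=(\gamma_1,\ldots,\gamma_d)$ satisfies $\|c\|\leq W$, and we only use $|c|<m$. By Lemma \ref{count}(iii), the codimension is at most
$$(\kappa+1)^{\kappa+1}\,m^r\,(7dm\kappa)^{\kappa+2}\cdot8d\exp\bigl(-\tfrac12d^{\eta/(1+\eta)}\bigr)\cdot sV.$$
As $m=d^3$, the factor of $sV$ tends to $0$ when $d$ grows. We conclude by (\ref{dimU}).
\end{proof}

\section{From the rows to the whole variety}\label{secprop}

\subsection*{Context}
We are in the setting of Theorem \ref{grid}, and constants depend only on $r,h,\ell,\varepsilon$. There are at most $hs^r$ grid points, so we may assume $k<s$. For each $\kappa$, fix $d=d(\kappa)$ such that Lemmas \ref{count}, \ref{point} and \ref{row} apply and $\eta m\geq r$. We only use the complexities
$$\kappa_0:=1,\qquad\kappa_{j+1}:=2d(\kappa_j)^3\qquad(0\leq j\leq1/\eta+7),$$
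which are constants. We may assume that $s$ and $p$ exceed any given constant. Indeed, otherwise $k$ is bounded and $L_k$ has $q^{O(1)}$ elements, which can all be tested; the size of the list in this case is treated at the end of Section \ref{secend}. Finally, set
$$\tau:=k/s+6\eta.$$

\begin{defn}
A \textit{system of complexity $\kappa$} is a family $(R_b)_{b\in S^{r-1}}$ of equations of complexity $\kappa$. It \textit{catches} $f$ on the row $b$ if this row is regular and $R_b[f_b]=0$. It has \textit{density $\rho$} if it catches each candidate on at least $\rho s^{r-1}$ rows.
\end{defn}

The rows in question depend on the candidate and are unknown to the algorithm. To a system we attach the space
$$\cQ:=\bigcap_{b\in S^{r-1}}\cU(b,R_b).$$
By Lemma \ref{row} and (\ref{iso}), it is nonzero and satisfies
\begin{equation}\label{codimQ}
\codim\cQ\leq\tfrac\eta2\,s^{r-1}\dim U.
\end{equation}

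\begin{lem}\label{residual}
Consider a system of density $\rho$, an element $Q\in\cQ$ and a candidate $f$. Then $F:=\Phi_w^{2\lceil W\rceil}Q[f]$ lies in $A$. If $F\neq0$, then
$$\deg_x\Nm(F)\leq hms(\tau-\rho).$$
\end{lem}

\begin{proof}
By Lemma \ref{denominators}, $\Phi_w^{2j}f^{[j]}\in L_{k+2jh}$. Hence $F$ is a polynomial of degree at most
$$\eta ms+rs+(1+3\eta)mk+2h\lceil W\rceil\leq ms\tau,$$
where we used $k<s$, $r\leq\eta m$ and the fact that $s$ is large. By (\ref{norm}), the total degree of $\Nm(F)$ is at most $hms\tau$.

Suppose that $f$ is caught on the row $b$. The polynomial $\Phi(x,b,w)$ has $h$ distinct roots in $K$, which lift by Hensel's lemma to roots of $\Phi$ in $K[[y-b]]$. They define homomorphisms
$$\iota_1,\ldots,\iota_h:A[1/\Phi_w]\longrightarrow K[[y-b]]$$
commuting with $\partial$. The constant term of $\iota_\nu(f)$ is a conjugate of $f_b$ over $\F_q(x)$, so it is a solution of $R_b$. Lemma \ref{row} gives $\iota_\nu(F)\in(y-b)^m$, and therefore
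$$\Nm(F)=\iota_1(F)\cdots\iota_h(F)\in(y-b)^{hm}.$$

Let $G(y)\neq0$ be the leading coefficient of $\Nm(F)$ with respect to $x$. It has multiplicity at least $hm$ at $\rho s^{r-1}$ or more points of $S^{r-1}$. By (\ref{SZ}), $\deg G\geq hms\rho$. The result follows from $\deg_x\Nm(F)+\deg G\leq\deg\Nm(F)$.
\end{proof}

\begin{prop}\label{step}
From a system of complexity $\kappa_j$ and density $\rho\leq\tau$, one can compute in polynomial time a system of complexity $\kappa_{j+1}$ and density $\rho+\eta$.
\end{prop}

\begin{proof}
\textbf{Step 1. The new system.}
Let $\cQ_b\subset U$ be the image of $\cQ$ under $y=b$. Through (\ref{iso}) we have $\cQ\subset\prod_b\cQ_b$, so that $\sum_b\codim\cQ_b\leq\codim\cQ$. Call $b$ \textit{exceptional} if $\codim\cQ_b>\frac12\dim U$. By (\ref{codimQ}), at most $\eta s^{r-1}$ rows are exceptional. For these rows, set $R^+_b:=1$.

For any other row, consider the at most $h\ell s$ pairs $(x(P),z)$, where $P\in\Delta$ lies on the row and $z\in\Lambda_P$. By Lemma \ref{point}, the intersection of the spaces $U(x(P),z)$ has codimension less than $\frac12\dim U$. So it contains a nonzero element $R_b^+$ of $\cQ_b$. This is an equation of complexity $2m=\kappa_{j+1}$. All the linear systems solved here have size $O(s^r)$.

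\medbreak
\noindent\textbf{Step 2. A row with large agreement is caught.}
Let $f$ be a candidate. Denote by $a_b$ the number of unramified $P\in\Delta$ on the row $b$ such that $f(P)\in\Lambda_P$. Assume that $b$ is regular, is not exceptional, and that $R_b^+[f_b]\neq0$. We claim that
\begin{equation}\label{small}
a_b\leq hs(\tau-\rho).
\end{equation}
Choose $Q\in\cQ$ with image $R_b^+$, and let $F$ be as in Lemma \ref{residual}. Then $F_b$ is a nonzero element of the function field of the row, so its norm $\Nm(F)(x,b)$ is a nonzero polynomial.

Fix $a\in S$. The points counted by $a_b$ which lie above $x=a$ give distinct roots $w(x)\in\F_q[[x-a]]$ of $\Phi(x,b,w)$. By Lemma \ref{point}, $F(x,b,w(x))$ is divisible by $(x-a)^m$ for each of them. The factors of the norm coming from the other roots are integral over $\F_q[[x-a]]$. Summing over $a$, we find that $\Nm(F)(x,b)$ has at least $ma_b$ zeros, counted with multiplicity. Now (\ref{small}) follows from Lemma \ref{residual}.

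\medbreak
\noindent\textbf{Step 3. The new density.}
Suppose that the new system catches $f$ on exactly $\rho's^{r-1}$ rows. By Lemma \ref{basic}(ii), since $s$ is large, at most $\eta s^{r-1}$ rows are not regular and at most $\eta hs^r$ grid points are ramified. Use $a_b\leq hs$ on the rows which are caught, exceptional or not regular, and use (\ref{small}) on the others. As $\tau-\rho\geq0$, we obtain
$$(hk+\varepsilon s)s^{r-1}\leq hs^r(\rho'+3\eta+\tau-\rho).$$
Since $\varepsilon\geq10h\eta$ and $\tau=k/s+6\eta$, this gives $\rho'\geq\rho+\eta$.
\end{proof}

\begin{cor}\label{global}
There are constants $d$ and $\kappa$ with the following property. For each $i\in\{1,\ldots,r\}$, one can compute in polynomial time a nonzero
$$Q_i\in\F_q[x_1,\ldots,x_r,Y_0,\ldots,Y_d],$$
of degree at most $\kappa$ in the $Y_j$ and at most $\kappa s$ in the $x_j$, such that every candidate satisfies $Q_i[f]=0$ for the derivation $\partial/\partial x_i$.
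\end{cor}

\begin{proof}
By symmetry, take $i=1$. The system $R_b=1$ has density $0$. Apply Proposition \ref{step} until the density $j\eta$ exceeds $\tau$. This takes at most $1/\eta+7$ rounds. Let $Q_1$ be a nonzero element of the space $\cQ$ attached to the last system. The bound of Lemma \ref{residual} is now negative, so $Q_1[f]=0$ for every candidate.
\end{proof}

\section{End of the proof of Theorem \ref{grid}}\label{secend}

\subsection*{Context}
The constants $d,\kappa$ and the polynomials $Q_i$ are those of Corollary \ref{global}. Equations with index $i$ refer to the derivation $\partial/\partial x_i$. We write $\mathbf{e}_i$ for the $i$--th basis vector of $\mathbf{N}^r$.

\begin{proof}[Proof of Theorem \ref{grid}]
\textbf{Step 1. A nonsingular point.}
Let $f$ be a candidate. By Lemma \ref{separant}, each $Q_i$ has a partial derivative $R_i$, of order $e_i\leq d$ and separant $\sigma_i$, such that $R_i[f]=0$ and $\sigma_i[f]\neq0$. The element
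$$\Phi_w\prod_{i=1}^r\Phi_w^{2d\kappa}\sigma_i[f]$$
of $A$ is nonzero, and its norm has degree at most $C_1s$ for a constant $C_1$. Fix a set $T\subset\F_{q^2}$ with $C_1s+1$ elements, which is possible as $q\geq s$ is large. The norm is nonzero at some point of $T^r$. At any point $P\in X$ above it, $\Phi_w$ and all the $\sigma_i[f]$ are nonzero. This point is defined over $\F_{q'}$, where $q':=q^{2\cdot h!}$. Altogether there are $O(s^r)$ possibilities for $(P,R_1,\ldots,R_r)$.

\medbreak
\noindent\textbf{Step 2. The Taylor coefficients.}
The $u_i:=x_i-x_i(P)$ are local coordinates at $P$. Write $f=\sum c_\alpha u^\alpha$, and call $c_\alpha$ \textit{initial} if all the $\alpha_i$ are at most $d$. The values $\sigma_i[f](P)$ depend only on initial coefficients.

Let $|\alpha|\leq hk$ with $\alpha_i>d$ for some $i$, and set $\gamma:=\alpha-e_i\mathbf{e}_i\neq0$. The coefficient of $u^\gamma$ in $R_i[f]=0$ gives a relation
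\begin{equation}\label{recursion}
\binom{\alpha_i}{e_i}\,\sigma_i[f](P)\,c_\alpha=G_\alpha.
\end{equation}
Here $G_\alpha$ is a known polynomial in the $c_\beta$ with $|\beta|<|\alpha|$. Each of its monomials is a product of at most $\kappa$ coefficients $c_\beta$, with
\begin{equation}\label{weights}
\textstyle\sum|\beta|\leq|\alpha|+\kappa d.
\end{equation}
Indeed, the coefficient of $u^{\gamma'}$ in $f^{[j]}$ is $\binom{\gamma'_i+j}{j}c_{\gamma'+j\mathbf{e}_i}$. For $\gamma'\leq\gamma$ and $j\leq e_i$, it involves $c_\alpha$ only when $\gamma'=\gamma$ and $j=e_i$.

The binomial coefficient in (\ref{recursion}) is nonzero because $\alpha_i\leq hk<p$. Hence the $(d+1)^r$ initial coefficients determine all the $c_\alpha$ with $|\alpha|\leq hk$. By Lemma \ref{basic}(i), these determine $f$.

\medbreak
\noindent\textbf{Step 3. The algorithm.}
Compute $Q_1,\ldots,Q_r$. Run through all $(P,R_1,\ldots,R_r)$ and all initial coefficients in $\F_{q'}$ for which the separants do not vanish. Each time, apply (\ref{recursion}), solve a linear system to find an $f\in L_k$ with these Taylor coefficients if there is one, and check its agreement. This finds all the candidates in time $q^{O(1)}$.

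\medbreak
\noindent\textbf{Step 4. The size of the list.}
We first claim that an irreducible subvariety $Z$ of $L_k\otimes\overline{\F}_q$ contains at most $(\ell n)^{\dim Z}\deg Z$ candidates, where $n=|\Delta|\geq1$. Consider the at most $\ell n$ hyperplanes $\{g\ |\ g(P')=z\}$, with $P'\in\Delta$ and $z\in\Lambda_{P'}$. By Lemma \ref{basic}(i), a candidate is the only common point of those which contain it. So, if $\dim Z>0$, each candidate in $Z$ lies on such a hyperplane not containing $Z$. The claim follows by induction from B\'ezout's theorem.

Now fix $(P,R_1,\ldots,R_r)$. Regard the initial coefficients and the inverses of the $\sigma_i[f](P)$ as independent variables. Then (\ref{recursion}) expresses $c_\alpha$ as a polynomial in these variables, of degree at most $C_2(|\alpha|+1)^2$ for a constant $C_2\geq1$. To see this, set $M:=\kappa(d+1)$ and choose $C_2$ to cover the range $|\alpha|\leq M^2$. Beyond this range, (\ref{weights}), the inequalities $|\beta|<|\alpha|$ and convexity give, for each monomial of $G_\alpha$,
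$$\textstyle\sum(|\beta|+1)^2\leq|\alpha|^2+M^2\leq(|\alpha|+1)^2-1,$$
and induction applies.

By Step 2, $f$ is a linear function of the $c_\alpha$ with $|\alpha|\leq hk$. Thus the candidates attached to $(P,R_1,\ldots,R_r)$ lie in the image of a polynomial map of degree $O(s^2)$ in a bounded number of variables. The closure of this image is irreducible, of bounded dimension and of degree $s^{O(1)}$. The claim bounds the number of candidates by $s^{O(1)}$. Finally, in the case of bounded $k$ set aside in Section \ref{secprop}, apply the claim to the whole space $L_k\otimes\overline{\F}_q$.
\end{proof}

\section*{Conclusion}

In large characteristic, codes on a variety of any dimension can be list decoded almost up to the designed distance. For Reed--Muller codes on product sets, this is the true minimum distance.

The result has clear limits. The exponent of the running time grows very fast with $1/\varepsilon$, so the algorithm is not practical. The proof does not cover small characteristic, nor varieties whose degree grows with the field, such as Hermitian varieties. Finally, for $h>1$ the true minimum distance may exceed $\delta$, and we do not reach the sharper bounds that Seshadri constants can give \cite{Hansen}.

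\appendix
\section{Counting monomials}\label{append}

\begin{proof}[Proof of Lemma \ref{count}]
Let $N(a,t)$ be the number of $c\in\mathbf{N}^d$ with $\|c\|\leq a$ and $|c|\leq t$. Let $V(a,t)$ be the volume of the corresponding region of $\mathbf{R}_{\geq0}^d$. Comparing with the cubes $c+[0,1)^d$ gives
$$V(a,t)\leq N(a,t)\leq V(a+d^2,t+d).$$
The change of variables $v_i:=c_i+\cdots+c_d$ preserves volume. It maps the orthant onto the cone $v_1\geq\cdots\geq v_d\geq0$, with $|c|=v_1$ and $\|c\|=\sum v_i$. By symmetry,
$$V(a,t)=\frac1{d!}\operatorname{vol}\Bigl\{v\in[0,t]^d\ \Big|\ \sum v_i\leq a\Bigr\},\qquad V(a,\infty)=\frac{a^d}{(d!)^2}.$$
Set $\lambda:=d/W$, so that $\lambda m=(\log d)/(1+\eta)$.

\smallbreak
(i) Let $t:=(1+2\eta)m$, which is less than $W$ for large $d$. The condition $v_i>t$ cuts out a proportion $(1-t/W)^d\leq\exp(-\lambda t)$ of the simplex. Hence
$$V(W,t)\geq\bigl(1-d\exp(-\lambda t)\bigr)V=\bigl(1-d^{-\eta/(1+\eta)}\bigr)V\geq V/2.$$

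(ii) The number is at most
$$\Bigl(1+\frac{m+d^2}{W}\Bigr)^dV\leq\exp\bigl(\lambda(m+d^2)\bigr)V\leq2d^{1/(1+\eta)}V.$$

(iii) Bound the indicator of $\sum v_i\leq W+d^2$ by $\exp\bigl(\lambda(W+d^2-\sum v_i)\bigr)$ and integrate over $[0,m+d]^d$. This gives
$$V(W+d^2,m+d)\leq V\cdot\frac{d!\exp(d)}{d^d}\cdot\exp(\lambda d^2)\cdot\bigl(1-\exp(-\lambda(m+d))\bigr)^d.$$
By Stirling's formula and $\lambda d^2\leq1$, the product of the two middle factors is at most $8d$. Since $\exp(-\lambda(m+d))\geq\frac12d^{-1/(1+\eta)}$, the last factor is at most $\exp\bigl(-\frac12d^{\eta/(1+\eta)}\bigr)$.
\end{proof}

\end{document}
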